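\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{thmK}{Theorem K}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Local control of cohomology in fusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $p\geq5$, a characteristic subgroup is constructed whose normalizer
controls mod $p$ cohomology in all degrees $n\leq p-2$, in every saturated
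fusion system. No characteristic subgroup does so in any degree $n\geq p-1$.
This determines the exact range of primes in Glauberman's problem on local
control of cohomology, in every degree $n\geq2$.
\end{abstract}

\maketitle

Glauberman's transfer theorem \cite{Gl} says that if $p\geq5$ and $S$ is a
Sylow $p$-subgroup of a finite group $G$, then $G$ and the normalizer of the
characteristic subgroup $K_\infty(S)$ have the same largest abelian
$p$-quotient. In particular they have the same mod $p$ cohomology in degree
one. D\'{\i}az, Glesser, Mazza and Park \cite{DGMP} extended this to saturated
fusion systems. Glauberman asked whether the same holds in each degree $n$ once
$p$ is large enough. Holt \cite{Holt} treated the Schur multiplier for
$p\geq11$. Miyamoto \cite{Miy} then gave a positive answer for all $n$, with a
bound on $p$ that is exponential in $n$. To our knowledge these have remained
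the best bounds. We find here the exact bound, in the setting of saturated
fusion systems.

\begin{thmK}
Let $p\geq5$. Every finite $p$-group $S\neq1$ has a nontrivial abelian
characteristic subgroup $K(S)$ such that, for each saturated fusion system $\F$
on $S$, restriction
\[
H^n(\F;\Fp)\longrightarrow H^n(N_\F(K(S));\Fp)
\]
is an isomorphism for all $n\leq p-2$.
\end{thmK}

The range cannot be enlarged. Proposition~\ref{P:sharp} shows that in any
degree $n\geq p-1$ the statement fails, already for finite groups, however the
characteristic subgroup is chosen. Thus for $n\geq2$, a characteristic subgroup
controlling $H^n$ in all finite groups exists if and only if $p\geq n+2$. In
particular, Holt's bound drops from $11$ to $5$. The case $(p,n)=(3,1)$ is not
considered here.

The transfer computation behind Theorem~K resembles that in Lynd's proof of the
Thompson--Lyons lemma \cite{Lynd}: in the Mackey decomposition the orbits of
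non-fixed points contribute nothing, while the number of fixed points is prime
to $p$. In degree $p-2$, the vanishing calls for an element acting
\emph{quadratically} on every chief factor, and $K(S)$ is designed to supply
one. Its definition is a variant of Puig's subgroup \cite[Appendix~B]{BG}.
Subgroups of class two are used as in Glauberman's $K_\infty$, and condition
(R1) below is adapted from Glauberman and Solomon \cite{GS}. We refer to
\cite{AKO} for background on fusion systems.

\section{Transfer and notation}

Groups are finite and act on the right. Cohomology has coefficients in $\Fp$
unless others are shown. Until Section~\ref{S:sharp}, $p\geq5$.

Let $\F$ be a fusion system on $S$. A class $x\in H^n(S)$ is \emph{stable} under
$\varphi\in\Hom_\F(R,S)$ if $\varphi^*x=x|_R$. The morphisms under which $x$ is
stable include those induced by $S$, and they are closed under composition,
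restriction and inversion. The classes stable under all of $\F$ form $H^n(\F)$.
By the theorem of Cartan and Eilenberg, $H^n(\F_S(G))=H^n(G)$ when $S$ is Sylow
in $G$.

An element $g$ is \emph{quadratic} on a module $V$ if $V(g-1)^2=0$; trivial
action is allowed. Let $q$ be a power of $p$. The \emph{natural} module for
$SL_2(q)$ is $\mathbb{F}_q^2$, regarded over $\Fp$. A simple
$\Fp SL_2(q)$-module is \emph{small} if it is trivial or natural. We use the
following results.

\begin{enumerate}
\item[(HH)] If a $p$-solvable group $X$ with $O_p(X)=1$ acts faithfully on an
$\Fp$-space, then each nontrivial $p$-element has minimal polynomial of degree
at least $p-1$ \cite[Theorem~B]{HH}.
\item[(QP)] If $O_p(X)=1$ and $X$ is generated by elements which are quadratic
on a faithful $\Fp X$-module, then $X$ is a central product of quasisimple
groups of Lie type in characteristic $p$. For a simple module this is
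Thompson's theorem on quadratic pairs \cite{Th}; see \cite{Tim,Ch} for proofs.
In general, $X$ is a subdirect product of its images on the composition
factors, and the statement follows.
\item[(SL)] An element of order $p$ in $SL_2(q)$ is quadratic on a simple module
if and only if the module is small, by Steinberg's tensor product theorem. For
$q>5$ the natural module has no nonsplit self-extension, and for $q=5$ the first
cohomology of the simple module of dimension $3$ is one-dimensional \cite{AJL}.
\end{enumerate}

\begin{lemma}\label{L:transfer}
Let $E$ be a normal $p$-subgroup of a group $P$ with $H=P/E\cong SL_2(q)$, and
let $B$ be a Borel subgroup of $H$. Assume that every chief factor of $P$ in $E$
is small. If $n\leq p-2$, then every class in $H^n(E)$ fixed by $B$ is fixed by
$H$.
\end{lemma}

\begin{proof}
Let $U=O_p(B)$ and $1\neq g\in U$. Let $M_1,\dots,M_t$ be the factors of a chief
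series of $P$ in $E$. By the spectral sequences of the corresponding central
extensions, each composition factor of the $H$-module $H^n(E)$ occurs in some
$\bigotimes_iH^{n_i}(M_i)$ with $\sum n_i=n$. Since
\[
H^k(M_i)=\bigoplus_{a+2b=k}\Lambda^a(M_i^*)\otimes S^b(M_i^*),
\]
it occurs in a tensor product of at most $n$ small modules. Such a product is
annihilated by $(g-1)^{n+1}$, and so by $(g-1)^{p-1}=1+g+\dots+g^{p-1}$. Hence
$\sum_{u\in U}u$ annihilates every composition factor of $H^n(E)$.

For a $B$-fixed vector $v$, let $\tr(v)=\sum_{h\in[B\backslash H]}vh$ be its
transfer. Suppose that $x\in H^n(E)$ is fixed by $B$, and put $v=x-\tr(x)$. As
$|H:B|=q+1$, we have $\tr(v)=0$. If $v\neq0$, let $\bar v\neq0$ be its image in
a simple quotient of the module that it generates. The group $U$ has one fixed
point and one regular orbit on $B\backslash H$. So for $w\in H-B$,
\[
0=\tr(\bar v)=\bar v+\bar vw\sum_{u\in U}u=\bar v,
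\]
a contradiction. Thus $x=\tr(x)$ is fixed by $H$.
\end{proof}

The next lemma shows that when the hypothesis of Lemma~\ref{L:transfer} fails,
it fails inside a subgroup of class at most two.

\begin{lemma}\label{L:minimal}
Let $E$ be a normal $p$-subgroup of a group $P$ with $H=P/E\cong SL_2(q)$. Let
$Y\leq E$ be normal in $P$, and minimal subject to containing a chief factor of
$P$ which is not small. Then the proper subgroups of $Y$ that are normal in $P$
generate a proper subgroup $Y_1$, the chief factor $M=Y/Y_1$ is not small, and
\[
[Y,E]\leq Y_1\leq Z(Y),\qquad [Y',P]=1.
\]
\end{lemma}

\begin{proof}
By minimality, all chief factors in $Y_1$ are small. So $Y_1<Y$, the factor $M$
is not small, and $[Y,E]\leq Y_1$. Let $z$ be the central involution of $H$.

Assume first that $[Y,Y_1]=1$. Then $Y'$ is a quotient of $\Lambda^2M$, and so
it is an $H$-module centralized by $z$. Its composition factors are small, hence
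trivial. As $H$ is perfect, $[Y',P]=1$, and we are done.

Assume now that $[Y,Y_1]\neq1$. Passing to a quotient of $P$, we may suppose
that $Z=[Y,Y_1]$ is a minimal normal subgroup. Commutation gives a nontrivial
$P$-equivariant homomorphism $Y\to\Hom(Y_1,Z)$, whose kernel must lie in $Y_1$.
So $M$ is a composition factor of $\Hom(V,Z)$ for some small module $V$, and
both $V$ and $Z$ must be natural. In particular $z$ centralizes $M$.

Over $\overline{\mathbb{F}}_p$, the module $M$ is a sum of pairwise
nonisomorphic simple modules. Each is either the symmetric square of a twist of
the two-dimensional module, or the tensor product of two distinct twists. All of
these are orthogonal, so $M$ has no nonzero invariant alternating form. On the
other hand $Y'/Z$ is a quotient of $\Lambda^2M$ whose composition factors are
trivial, as above. Therefore $Y'=Z$.

Set $\bar Y=Y/Z(Y)$. This is an $\Fp P$-module with a unique maximal submodule
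and with top $M$. Commutation is a nondegenerate, $P$-equivariant, alternating
map $\beta\colon\bar Y\times\bar Y\to Z$. Let $I$ be the augmentation ideal of
$\Fp E$, and put $\tilde M=\bar Y/\bar YI$. This is an indecomposable $H$-module
with top $M$. So $z$ centralizes it, and the composition factors of its radical
are trivial. As $z$ inverts $Z$, it follows that $\bar YI\neq0$.

Choose $k\geq1$ maximal with $N=\bar YI^k\neq0$. Let $a\mapsto a^*$ be the
linear extension to $\Fp E$ of inversion. Since $E$ centralizes $Z$, we have
$\beta(ya,y')=\beta(y,y'a^*)$. Hence $\beta(\bar YI,N)=0$, and $\beta$ induces a
pairing $\tilde M\times N\to Z$ under which no nonzero element of $N$ is
orthogonal to $\tilde M$. Thus $z$ inverts $N$, and the composition factors of
the $H$-module $N$ are natural. Also $N=\tilde MI^k$, and
\begin{equation}\label{E:sym}
\beta(m,m'a)=-\beta(m',ma^*)\qquad\text{for } m,m'\in\tilde M,\ a\in I^k.
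\end{equation}
We shall contradict $N\neq0$.

Suppose that $q>5$, so that $N$ is a direct sum of natural modules by (SL). Let
$g\in H$ have order $p$, let $B$ be the Borel subgroup containing $g$, and let
$Z_+=[Z,g]$. We claim that the subspace
\[
N_+=\{v\in N\mid\beta(\tilde M,v)\subseteq Z_+\}
\]
is zero. It is $B$-invariant. If it is nonzero, it therefore contains the
$B$-invariant $\mathbb{F}_q$-line of some natural submodule $V\leq N$. Identify
$V$ with $Z$. Conjugating by $H$, we see that each element of $\tilde M$ induces
an additive map $V\to Z$ preserving every $\mathbb{F}_q$-line. Such a map is a
scalar. So $H$ centralizes the image of $\tilde M$ in $\Hom(V,Z)$. This is
impossible, because the image is nonzero and $\tilde M$ has no trivial quotient.

Since $g$ is not quadratic on $M$, we may choose $m\in\tilde M(g-1)^2$ outside
the radical. As $g$ is quadratic on $N$ and on $Z$, the operator $(g-1)^2$ sends
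$f\in\Hom(N,Z)$ to the composite $-2(g-1)f(g-1)$. Hence
$\beta(m,N)\subseteq Z_+$, and \eqref{E:sym} gives $mI^k\subseteq N_+=0$. The
elements of $\tilde M$ annihilated by $I^k$ form a submodule, and $m$ generates
$\tilde M$. So $N=0$.

Suppose finally that $q=5$. Then $M$ has dimension $3$. By (SL), $\tilde M$ is a
quotient of the module $\{x\in\mathbb{F}_5^5\mid\sum x_i=0\}$ for
$H/\gen{z}\cong A_5$, which is a nonsplit extension of a trivial submodule by
$M$. Fix an index $t$, let $H_t\cong SL_2(3)$ be its stabilizer, and let
$M_t\leq\tilde M$ be the image of the subspace $x_t=0$. As modules for the
$5'$-group $H_t$, we have $M_t\cong\mathfrak{sl}(Z)$ and $N\cong Z\otimes N_0$
with $N_0$ trivial. Since
$\operatorname{End}(Z)=\mathfrak{sl}(Z)\oplus\mathbb{F}_5$, there is a linear
form $\lambda$ on $N_0$ with
\[
\beta(s,v\otimes e)=\lambda(e)\,vs\qquad\text{for } s\in\mathfrak{sl}(Z),\
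v\in Z,\ e\in N_0.
\]
Thus $\beta(s,N)$ lies in a line if $s$ has rank one, whereas $\beta(M_t,w)$ is
$0$ or $Z$ for each $w\in N$. By \eqref{E:sym}, $\beta(M_t,sI^k)=0$ for all $s$
of rank one. These span $\mathfrak{sl}(Z)$, so $\beta(M_t,M_tI^k)=0$. Now
$\tilde M$ is spanned by the images of the differences of two standard basis
vectors, and any two of these lie in a common $M_t$. Hence
$\beta(\tilde M,N)=0$, and again $N=0$.
\end{proof}

\section{The subgroup $K(S)$}

\begin{definition}\label{D:K}
Let $S$ be a $p$-group and $U\leq S$. A subgroup $X\leq S$ is \emph{$U$-rigid}
if $U$ normalizes $X$, if $X'\leq Z(X)$, and if for all $u\in U$,
\begin{enumerate}
\item[(R1)] $[X,u,u]\leq Z(X)$ implies $[X,u]\leq Z(X)$, and
\item[(R2)] $[X,u,u,u]\leq Z(X)$ implies $[X',u]=1$.
\end{enumerate}
An element $g\in U$ is \emph{$U$-tame in $S$} if
\[
[X,g]\leq Z(X)\quad\text{and}\quad[Z(X),g,g]=1
\]
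for every $U$-rigid $X\leq S$. The subgroup $U$ is \emph{tame in $S$} if it is
generated by its $U$-tame elements.
\end{definition}

Every abelian subgroup normalized by $U$ is $U$-rigid. If $U_1\leq U$, then a
$U$-rigid subgroup is $U_1$-rigid. It follows that the join of tame subgroups is
tame. Let $W(S)$ be the largest tame subgroup of $S$, and set
\[
K(S)=Z(W(S)).
\]
Both subgroups are characteristic in $S$. Note that if $U\leq Q\leq S$ and $U$
is tame in $S$, then $U$ is tame in $Q$.

Write $A(S)$ for the subgroup generated by the abelian normal subgroups of $S$.
If $g$ lies in one of these and normalizes $X$, then $[X,g,g]=1$. So (R1) shows
that $A(S)$ is tame. Moreover $A(S)$ contains a maximal abelian normal subgroup,
which is self-centralizing. Thus
\begin{equation}\label{E:A}
C_S(A(S))\leq A(S)\leq W(S),
\end{equation}
and $Z(S)\leq K(S)$.

\begin{proposition}\label{P:main}
Let $G$ be a group with Sylow $p$-subgroup $S$, and put $Q=O_p(G)$. Assume
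\begin{enumerate}
\item[(1)] $C_G(Q)\leq Q$,
\item[(2)] each normal subgroup $N$ of $G$ satisfies $G=NS$ or $S\cap N\leq Q$,
and
\item[(3)] $K(S)$ is not normal in $G$.
\end{enumerate}
Then $G=G_0S$ for a normal subgroup $G_0\geq Q$ such that $G_0/Q$ is a central
product of quasisimple groups $L_1,\dots,L_r$ of Lie type in characteristic $p$,
permuted transitively by $S$.

Suppose that the $L_i$ have Lie rank one. Let $H_i\cong SL_2(q)$ be generated by
the centers of $(S/Q)\cap L_i$ and of another Sylow $p$-subgroup of $L_i$, and
let $\hat H_i$ be its preimage in $G$. Then every chief factor of $\hat H_i$ in
$Q$ is small.
\end{proposition}

\begin{proof}
Write $\bar G=G/Q$ and $A=A(Q)$, and let $D$ be the preimage of
$O_{p'}(\bar G)$. By \eqref{E:A}, a $p'$-element which centralizes $A$ also
centralizes $Q$, and so is trivial. Hence $C_G(A)\leq A$, and $\bar G$ acts
faithfully on the direct sum of the chief factors of $G$ in $A$. Call a chief
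factor $M$ of $G$ in $Q$ \emph{noncentral} if $O^p(G)$ acts nontrivially on it.
By (2), $C_G(M)\leq D$ for each such $M$.

We first find a subset $\Gamma\subseteq S$, not contained in $Q$, whose elements
centralize $\bar D$ and are quadratic on some fixed noncentral chief factor $M$.
There are two cases.

\smallskip
\emph{Case 1: some $W(Q)$-rigid subgroup $X\leq S$ is not contained in $Q$.}
Take $\Gamma=X$. If $u$ lies in an abelian normal subgroup of $Q$, then
$[X,u]\leq Q$, and so $[X,u,u,u]=1$. By (R2), $A$ centralizes $X'$. As $A$ and
$X$ normalize each other,
\[
[A,X,X]\leq A\cap X'\leq Z(A).
\]
If $u\in Z(A)$, then $[X,u,u]=1$ because $Z(A)$ is normal in $S$. So
$[Z(A),X]\leq Z(X)$ by (R1), and $[Z(A),X,X]=1$. Therefore the elements of
$\Gamma$ are quadratic on every chief factor of $G$ in $A$. They centralize
$\bar D$ by (HH). As $G\neq S$, one of these chief factors is noncentral.

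\smallskip
\emph{Case 2: every $W(Q)$-rigid subgroup of $S$ is contained in $Q$.} Then
$W(Q)$ is tame in $S$, so $W(Q)\leq W:=W(S)$. If $W\leq Q$, then $W=W(Q)$,
against (3). Take for $\Gamma$ the set of $W$-tame elements of $W$.

We have $K(S)\leq C_S(W(Q))=Z(W(Q))$. By (3), $O^p(G)$ does not centralize
$K(S)$, so $Z(W(Q))$ contains a noncentral chief factor $M$. Since $Z(W(Q))$ is
abelian and normalized by $W$, the elements of $\Gamma$ are quadratic on $M$.

Suppose that $[\bar D,W]\neq1$, and let $\Delta$ be the subgroup generated by
the $p'$-elements in its preimage. Then $\Delta$ is normal in $DS$. Choose
$Y\leq Q$ normal in $DS$ and minimal with $[Y,\Delta]\neq1$. Then
$Y=[Y,\Delta]\leq\Delta$. So $Y_1=C_Y(\Delta)$ lies in $Z(Y)$, and $Y/Y_1$ is a
chief factor of $DS$ which $\Delta$ does not centralize.

By (HH), any element of $S$ acting nontrivially on $Y/Y_1$ has minimal
polynomial of degree at least $4$. If $Y$ is abelian, it follows that $\Gamma$
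centralizes $Y/Y_1$. If $Y$ is nonabelian, then $Y_1=Z(Y)$ and it follows that
$Y$ is $W$-rigid, so that again $\Gamma$ centralizes $Y/Y_1$. But then $\Delta$
centralizes $Y/Y_1$, a contradiction. Hence $\Gamma$ centralizes $\bar D$.

\smallskip
In both cases, put $G_0=\gen{\Gamma^G}Q$. Then $G=G_0S$ by (2). The module $M$
is semisimple for $G_0$, so (QP) applies to $G_0/C_{G_0}(M)$. The kernel of
$\bar G_0$ on $M$ lies in $\bar D$, and so it is a central $p'$-subgroup. As
$\bar G_0$ is generated by $p$-elements, it is itself a central product of
quasisimple groups $L_1,\dots,L_r$ of Lie type in characteristic $p$, with
centers of order prime to $p$. Each acts nontrivially on $M$. By (2) they are
conjugate in $G$, and hence under $S$.

Now assume that the $L_i$ have rank one, so that $L_i/Z(L_i)$ is $PSL_2(q)$ or
$PSU_3(q)$. Put $U_i=\bar S\cap L_i$. For $g\in\Gamma$ write
$\bar g=g_1\cdots g_r$ with $g_i\in U_i$. On a composition factor of $M$ for
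$L_i\gen{\bar g}$, the elements $\bar g$ and $g_i$ act alike. So $g_i$ is
quadratic on some nontrivial simple $L_i$-module.

By (SL), no element of order $p$ in $PSL_2(q)$ is quadratic on a nontrivial
simple module. Thus $L_i\cong SL_2(q)$ in the linear case. In the unitary case,
each element of $U_i-Z(U_i)$ is regular unipotent and lies in a subgroup
$\Omega_3(q)\cong PSL_2(q)$. Hence $g_i\in Z(U_i)$ in either case.

By transitivity, it suffices to prove the last assertion for one index $i$, and
we choose $i$ so that $g_i\neq1$ for some $g\in\Gamma$. Let $E$ be the preimage
of $\prod_{j\neq i}Z(U_j)$, and put $P=E\hat H_i$. Then $P/E\cong SL_2(q)$,
$\Gamma\subseteq P$, and $g\notin E$. The chief factors of $P$ in $Q$ remain
simple for $\hat H_i$. Suppose that one of them is not small, and choose
$Y\leq Q$ and $Y_1$ as in Lemma~\ref{L:minimal}. By (SL), no $p$-element of
$P-E$ is quadratic on $Y/Y_1$.

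In Case 1, each $y\in Y$ lies in the abelian normal subgroup $\gen{y}Y_1$ of
$Q$. So $Y\leq A$, and $g$ is quadratic on $Y/Y_1$, a contradiction.

In Case 2, $W\leq P$. If $Y$ is abelian, then $[Y,g,g]=1$ as $g$ is $W$-tame,
which is again a contradiction. So $Y$ is nonabelian and $Y_1=Z(Y)$. An element
of $W$ which is quadratic on $Y/Y_1$ lies in $E$, and so centralizes $Y/Y_1$.
Also $[Y',W]=1$. Thus $Y$ is $W$-rigid, and $g$ centralizes $Y/Y_1$. This last
contradiction completes the proof.
\end{proof}

\section{Proof of Theorem K}

The induction requires a relative statement. For a normal subgroup $C<T$ of a
$p$-group $T$, let $K_C(T)$ be the preimage of $K(T/C)$. Theorem~K is the case
$C=1$ of the following.

\begin{proposition}\label{P:rel}
Let $\F$ be a saturated fusion system on $S$. Let $C<S$ be normal in $\F$, with
$\Aut_\F(C)$ a $p$-group. If $n\leq p-2$, then every class $x\in H^n(S)$ which
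is stable under $N_\F(K_C(S))$ is stable under $\F$.
\end{proposition}

\begin{proof}
Choose a counterexample with $|S:C|$ minimal, and then with as few morphisms as
possible. Let $\M$ be the set of morphisms of $\F$ under which $x$ is stable. By
minimality,
\begin{equation}\label{E:proper}
\text{every proper saturated subsystem of $\F$ over $S$ lies in $\M$.}
\end{equation}
Put $Q=O_p(\F)$. As $K_C(S)$ is not normal in $\F$, we have $Q<S$.

\smallskip
\emph{Step 1: $Q>C$.} By Alperin's fusion theorem there is $R>C$ with
$N_\F(R)\not\subseteq\M$. Choose $R$ with $T=N_S(R)$ of largest order, and
suppose that $T<S$. Again by Alperin's theorem, any morphism defined on $T$ is a
composite of restrictions of automorphisms of subgroups which contain $C$ and
have order at least $|T|$. These subgroups have normalizers of order greater
than $|T|$, so the morphism lies in $\M$.

Some morphism defined on $T$ carries $R$ to a fully normalized conjugate, so we
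may assume that $R$ is fully normalized. Since $N_S(T)>T$ normalizes $K_C(T)$,
we have $N_\F(K_C(T))\subseteq\M$. Induction, applied to $N_\F(R)$ and $x|_T$,
now gives $N_\F(R)\subseteq\M$, a contradiction. So $T=S$, and $N_\F(R)=\F$ by
\eqref{E:proper}. Thus $Q\geq R>C$.

\smallskip
\emph{Step 2: $C_S(Q)\leq Q$.} By the Frattini argument \cite{KL}, $\F$ is
generated by the saturated subsystems $S\,C_\F(Q)$ and $N_\F(QC_S(Q))$. If
$C_S(Q)\not\leq Q$, then the second is proper. So $\F=S\,C_\F(Q)$ by
\eqref{E:proper}, and $\Aut_\F(Q)$ is a $p$-group. Since $K_Q(S)>Q$, the
subsystem $N_\F(K_Q(S))$ is proper and lies in $\M$. By Step 1 we may apply
induction with $Q$ in place of $C$, and we find that $x$ is stable under $\F$, a
contradiction.

\smallskip
\emph{Step 3: passage to a group.} By the model theorem
\cite[Theorem~I.4.9]{AKO}, $\F=\F_S(G)$ for a group $G$ with Sylow subgroup $S$,
with $O_p(G)=Q$, and with $C_G(Q)\leq Q$. Since $\Aut_G(Q)=G/Z(Q)$, it follows
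from \eqref{E:proper} that
\begin{equation}\label{E:over}
\F_S(G_1)\subseteq\M\qquad\text{whenever } S\leq G_1<G.
\end{equation}

Let $N$ be normal in $G$, with $S\cap N\not\leq Q$, and suppose that $R$ and
$R^g$ lie in $S$. Write $g=ab$ with $a\in N$ and $b\in N_G(S\cap N)$. Then
$R^a\leq N_N(S\cap N)S$, so by Sylow's theorem we can adjust $a$ and $b$ to get
$R^a\leq S$. Hence $\F$ is generated by the fusion systems of $NS$ and
$N_G(S\cap N)$. The latter group is proper, so $G=NS$ by \eqref{E:over}.

The subgroup $C$ is normal in $G$ and is centralized by $O^p(G)$. So $Q/C$ is
self-centralizing in $G/C$. Also $K(S/C)$ is not normal in $G/C$. Thus
Proposition~\ref{P:main} applies to $G/C$. We use its notation, with $G_0$ and
$\hat H_i$ now denoting preimages in $G$. Set
\[
S_0=S\cap G_0,\qquad B_0=N_{G_0}(S_0),\qquad B=N_G(S_0)=B_0S.
\]

\smallskip
\emph{Step 4: the $L_i$ have rank one.} The group $G$ acts on the building of
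$G_0/Q$, and $B$ is the stabilizer of a chamber $c$. As $p\geq5$, an element of
$S$ normalizing $L_i$ fixes each node of the diagram of $L_i$. If the rank is at
least two, we can therefore partition the set of all nodes into nonempty
$S$-invariant sets $I_1$ and $I_2$. Let $G_j<G$ be the stabilizer of the
$I_j$-residue containing $c$. Then $B\leq G_j$.

Suppose that $R$ and $R^g$ lie in $S$, so that $R$ fixes $c$ and $d=cg^{-1}$. We
show that $c_g|_R\in\M$ by induction on the distance from $c$ to $d$. If $d=c$,
then $g\in B$, and \eqref{E:over} applies.

Otherwise, for some $j$, the projection $c'$ of $d$ to the $I_j$-residue
containing $c$ is closer to $d$ than $c$ is. It is fixed by $R$. Write
$c'=ch^{-1}$ with $h\in G_j$. Then $R^h\leq B$, and after multiplying $h$ by an
element of $B$ we have $R^h\leq S$. Now $c_h|_R\in\M$ by \eqref{E:over}, and
induction applies to $R^h$ and $h^{-1}g$. Thus $x$ is stable under $\F$, a
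contradiction.

\smallskip
\emph{Step 5: $H^j(G_0)=H^j(B_0)$ for $j\leq n$.} Put $U_i=(S/Q)\cap L_i$, and
let $E_i$ be the preimage of $\prod_{k\neq i}U_k$. Then $[E_i,\hat H_i]\leq Q$.
By Proposition~\ref{P:main} and the triviality of the chief factors in $C$,
every chief factor of $E_i\hat H_i$ in $E_i$ is small.

Let $y\in H^j(S_0)$ be stable under $B_0$. Then $y|_{E_i}$ is fixed by a Borel
subgroup of $H_i$, and so by $H_i$, by Lemma~\ref{L:transfer}. By the
Borel--Tits theorem, a radical $p$-subgroup of $G_0$ lying in $S_0$ is the
preimage of a product of some of the $U_k$. Its normalizer is generated by $B_0$
and those $\hat H_i$ for which it lies in $E_i$. By Alperin's fusion theorem,
$y$ is stable under $G_0$.

\smallskip
We can now finish. Since $|G:B|$ is prime to $p$, the permutation module on the
cosets of $B$ has the form $\Fp\oplus V$. Its restriction to $G_0$ is the
permutation module on the cosets of $B_0$. By Shapiro's lemma,
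\[
H^*(B)=H^*(G)\oplus H^*(G;V),\qquad H^*(B_0)=H^*(G_0)\oplus H^*(G_0;V).
\]
Step 5 says that $H^j(G_0;V)=0$ for $j\leq n$. Hence $H^n(G;V)=0$ by the
Lyndon--Hochschild--Serre spectral sequence, and $H^n(G)=H^n(B)$. But $B<G$, so
$x\in H^n(B)$ by \eqref{E:over}. Thus $x$ is stable under $\F$, and this
contradiction completes the proof.
\end{proof}

For finite groups, Theorem~K also has an integral form.

\begin{corollary}[cf.\ \cite{Holt,Miy}]\label{C:groups}
Let $p\geq5$, let $S$ be a Sylow $p$-subgroup of a finite group $G$, and put
$N=N_G(K(S))$. Then for $n\leq p-2$,
\[
H^n(G;\Fp)\cong H^n(N;\Fp)\quad\text{and}\quad
H_n(G;\mathbb{Z}_{(p)})\cong H_n(N;\mathbb{Z}_{(p)}).
\]
In particular, the Schur multipliers of $G$ and $N$ have isomorphic Sylow
$p$-subgroups.
\end{corollary}

\begin{proof}
The first isomorphism holds because $N_{\F_S(G)}(K(S))=\F_S(N)$. For the second,
write the permutation module over $\mathbb{Z}_{(p)}$ on the cosets of $N$ as
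$\mathbb{Z}_{(p)}\oplus V$. By the first isomorphism and duality,
$H_n(G;V/pV)=0$. This group contains $H_n(G;V)/pH_n(G;V)$, so $H_n(G;V)=0$ by
Nakayama's lemma. Now apply Shapiro's lemma.
\end{proof}

\section{Degree $p-1$ and above}\label{S:sharp}

We end by showing that no other choice of subgroup does better. In this section
$p$ is any prime.

\begin{proposition}\label{P:sharp}
Let $n\geq p-1$, and let $S$ be the group of upper unitriangular matrices of
degree $m=2p+4$ over $\Fp$. For each nontrivial normal subgroup $N$ of $S$ there
is a finite group $G$ with Sylow $p$-subgroup $S$ such that restriction
$H^n(G)\to H^n(N_G(N))$ is not surjective.
\end{proposition}

\begin{proof}
For $1\leq i<m$, let $H_i\leq SL_m(p)$ be the copy of $SL_2(p)$ on the
coordinates $i$ and $i+1$. Let $T_i$ be its diagonal subgroup, and put
$G_i=\gen{S,H_i}$. Then $S$ is Sylow in $G_i$, and each proper subgroup of $G_i$
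containing $S$ lies in $ST_i$. The $G_i$ generate $SL_m(p)$, so $N$ fails to be
normal in one of them.

It is therefore enough to find, for each $i$, a class in $H^n(S)$ which is
stable under $ST_i$ but not under $G_i$. Using the graph automorphism, we may
assume that $i\leq p+2$. Write $\xi_{a,b}$ for the $(a,b)$ matrix entry.

Let $J=\{i+2,\dots,i+p\}$, and let $S$ act on $V=\Fp^J$ through the principal
submatrix on $J$. The map $(\xi_{i+1,j})_{j\in J}\colon S\to V$ is a crossed
homomorphism, and so it defines $\gamma\in H^1(S;V)$. Since $S$ acts trivially
on $\Lambda^{p-1}V\cong\Fp$, the $(p-1)$st cup power of $\gamma$ gives a class
$x\in H^{p-1}(S)$. The group $T_i$ multiplies $\gamma$ by scalars in
$\Fp^\times$, and hence it fixes $x$.

The entry $\xi_{m-1,m}$ defines a homomorphism $G_i\to\Fp$. Let
$y\in H^{n-p+1}(S)$ be the pullback along it of a nonzero class. Then $xy$ is
stable under $ST_i$.

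Let $A\leq S$ consist of the matrices whose nonzero off-diagonal entries lie in
the positions $\{i,i+1\}\times J$ and $(m-1,m)$. As $i+p\leq m-2$, this is an
elementary abelian subgroup normalized by $H_i$. We have
\[
(xy)|_A=\pm(p-1)!\;\xi_{i+1,i+2}\cdots\xi_{i+1,i+p}\cdot y|_A\neq0.
\]
A nondiagonal monomial element of $H_i$ replaces each $\xi_{i+1,j}$ by a nonzero
multiple of $\xi_{i,j}$, so it does not fix this class. Thus $xy$ is not stable
under $G_i$.
\end{proof}

\end{document}
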